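# Average shadowing implies ergodic universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact dynamical system with the average shadowing property is universal: every aperiodic ergodic system of smaller entropy is isomorphic to the natural extension of one of its invariant measures. No expansiveness is assumed. The theorem extends to actions of all countable amenable groups. As an application, an algebraic $\mathbb Z^d$-action of positive entropy is fully universal if and only if it has completely positive entropy. We also show that average shadowing does not imply asymptotic average shadowing, answering a question of Kulczycki, Kwietniak and Oprocha. Finally, density of ergodic measures alone gives every invariant measure a generic point.

## 1. Introduction

Throughout, $(X,\rho)$ is a compact metric space of diameter at most $1$.

Let $T\colon X\to X$ be continuous. A sequence $(x_n)_{n\ge0}$ is a *$\delta$-average pseudo-orbit* if the averages of $\rho(Tx_n,x_{n+1})$ over all sufficiently long intervals are less than $\delta$. The map has *average shadowing* if for every $\varepsilon>0$ there is $\delta>0$ such that each such sequence admits $x\in X$ with
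$$\limsup_{N\to\infty}\frac1N\sum_{n<N}\rho(T^nx,x_n)<\varepsilon .$$
It has *asymptotic average shadowing* if this upper limit can be made $0$ whenever $\frac1N\sum_{n<N}\rho(Tx_n,x_{n+1})\to0$.

For surjective maps, weak specification and almost specification each imply asymptotic average shadowing, which implies average shadowing [KŁO, KKO]. These shadowing properties are much weaker than specification: they hold for some minimal and some proximal systems [KŁO, CT]. Kwietniak, Łącka and Oprocha [KŁO] used asymptotic average shadowing to construct generic points. Behind their work lies a broader question: how much of the ergodic theory of systems with specification survives when orbits can only be traced on average?

### Previous results

A system is *universal* if every free ergodic system of entropy less than $h_{\rm top}$ is isomorphic to one of its invariant measures. It is *fully universal* if that measure can be taken with full support.

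* Universality was proved for full shifts by Krieger [Kr], for hyperbolic toral automorphisms by Lind and Thouvenot [LT], and for ergodic toral automorphisms by Quas and Soo [QS].
* Burguet [Bu] proved it under weak specification. Chandgotia and Meyerovitch [CM] proved it for $\mathbb Z^d$-actions under a marker condition that covers non-uniform specification.
* For general amenable groups it is known for subshifts with specification that contain a free point [DWWZ].
* A weaker conclusion, the existence of ergodic measures of all intermediate entropies, is known for asymptotically entropy expansive amenable actions with specification [LCZ] or with an approximate product property [ZR].
* Surjective maps with average shadowing have dense ergodic measures [BJK, CK].

### New results

Let $G$ be a countably infinite amenable group acting continuously on $X$. A nonempty finite set $F\subset G$ is *$(K,\delta)$-invariant* if $|\{g\in F:Kg\not\subset F\}|\le\delta|F|$. Here $K\subset G$ is always finite and contains the identity. "Sufficiently invariant" means $(K,\delta)$-invariant for suitable $K$ and $\delta>0$.

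**Definition.** The action has *mean tracing* if for every $\varepsilon>0$ there are $K,\delta$ with the following property. For any finitely many pairwise disjoint $(K,\delta)$-invariant sets $F_j$ and any points $x_j\in X$, there is $x\in X$ with
$$\sum_j\sum_{g\in F_j}\rho(gx,gx_j)<\varepsilon\sum_j|F_j| .$$

This property does not depend on the compatible metric. It follows from specification, from non-uniform specification and from the property in [ZR], by tracing on most of each $F_j$. It allows some of the sets $F_j$ to be missed entirely.

The *measure centre* $\Omega\subset X$ is the closure of the union of the supports of all invariant measures.

**Theorem A.** *Suppose the action has mean tracing and $G$ acts faithfully on $\Omega$. Let $(Y,\nu)$ be a free ergodic measure-preserving $G$-action on a standard probability space. If $h(\nu)<h_{\rm top}(X)$, or if $h_{\rm top}(X)=\infty$, then $X$ carries an invariant measure with support $\Omega$ that is isomorphic to $\nu$. Such measures accumulate weak$^*$ at every ergodic measure $\mu$ with $h(\mu)>h(\nu)$.*

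Faithfulness is clearly necessary. When $h_{\rm top}(X)>0$, it is automatic if $G$ has no nontrivial finite normal subgroup, by fact (F3) below.

**Corollary B.**

1. *Let $T\colon X\to X$ have average shadowing. Every aperiodic ergodic automorphism of entropy less than $h_{\rm top}(T)$ is isomorphic to the natural extension of a $T$-invariant measure with support $\Omega$.*
2. *Let $G$ act faithfully by automorphisms of a compact metrizable group. If Haar measure is a factor of an i.i.d. process, the action is fully universal.*
3. *A positive entropy $\mathbb Z^d$-action by automorphisms of a compact metrizable abelian group is fully universal if and only if Haar measure has completely positive entropy.*
4. *Every action with mean tracing, faithful or not, has ergodic measures of every entropy in $[0,h_{\rm top}(X))$.*

Part 1 covers almost specification and the proximal shift of [KŁO, §6]. Part 3 extends the Lind–Thouvenot and Quas–Soo theorems to all algebraic $\mathbb Z^d$-actions. For expansive actions, its "if" direction follows from [LS] and [CM]. Part 4 removes the expansiveness hypothesis of [LCZ, ZR] for all entropies below $h_{\rm top}$.

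The next two theorems complete the picture in [KŁO].

**Theorem C.** *There is a mixing subshift with dense periodic points that has average shadowing but not asymptotic average shadowing.*

This answers the second part of [KKO, Question 10.3], on which [CT] made partial progress. It also answers the closing question of [CK].

**Theorem D.** *Let $T\colon X\to X$ be continuous, and suppose the ergodic measures are dense among the invariant measures. Then every nonempty closed connected set of invariant measures is the set of limit points of $\frac1n\sum_{i<n}\delta_{T^ix}$ for some $x$. In particular, every invariant measure has a generic point. The hypothesis holds whenever $T$ has average shadowing.*

This conclusion was obtained from asymptotic average shadowing in [KŁO, DTY]. A version for average shadowing is stated in the preprint arXiv:1312.0292. Theorem D shows that no tracing hypothesis is needed beyond density of ergodic measures.

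### Method and scope

As in the Burton–Rothstein approach used in [QS], and its variant in [CM], we improve approximate embeddings successively. The difficulty is that mean tracing may corrupt any marker or block of data. We therefore use no markers. A random code, in the spirit of Shannon and of Slepian and Wolf, stores the data and also identifies its own position. Its tolerance to corruption does not depend on the block size.

We embed one ergodic system at a time. We do not claim the almost Borel universality that [Bu, CM] obtain under their hypotheses.

## 2. Preliminaries

In §§2–5, $(Y,\nu)$ is a free ergodic $G$-action. We regard finite partitions as finite-valued measurable maps $P$. We write $|P|$ for the size of the alphabet and $P_F(y)=(P(gy))_{g\in F}$. Along any Følner sequence,
$$h(P\mid R):=h(P\vee R)-h(R)=\lim_F H(P_F\mid R_F)/F|\!\!\!\!\!\!\!\;\;\,|\;\;.$$
That is, $h(P\mid R)$ is the limit of $H(P_F\mid R_F)$ divided by the cardinality of $F$. The binary entropy function is $H_2$. The Kantorovich metric on probability measures on $X$ is $W$. It induces the weak$^*$ topology and is convex.

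A *castle* is a finite family $\mathcal S$ of finite *shapes* $F\subset G$ with measurable *bases* $B_F\subset Y$, such that the sets $gB_F$ ($F\in\mathcal S$, $g\in F$) are pairwise disjoint. Its *tiles* are the sets $Fb$ with $b\in B_F$. Its *remainder* is the complement of their union.

Besides the variational principle, the ergodic theorems, and the inequalities of Fano and Shearer, we use three known facts.

* **(F1)** [OW; KL, Chapter 4] For $0<\beta<1/2$ there is $k$ with the following property. For all $K,\delta$ there are $(K,\delta)$-invariant sets $E_1,\dots,E_k$ and a castle with remainder of measure at most $\beta$, each of whose shapes is a subset of some $E_i$ of size at least $(1-\beta)|E_i|$.
* **(F2)** [OW, DP] A free ergodic action of finite entropy has a finite generating partition. If a free ergodic action has entropy at least $a\in(0,\infty)$, it has a finite partition of entropy $a$ whose translates are independent.
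* **(F3)** (Weiss; see [Me]) An ergodic action of positive entropy has finite stabilizers almost everywhere.

**Lemma 1.**

(a) *For all $K$ and $\delta,\kappa>0$ there is a castle with $(K,\delta)$-invariant shapes, remainder of measure less than $\delta$, and $\sum_{F\in\mathcal S}|F|^2e^{-\kappa|F|}<\delta$.*

(b) *Let $f$ be bounded and measurable, and let $\varepsilon>0$. In every castle with sufficiently invariant shapes, the tiles on which the average of $f$ differs from $\int f\,d\nu$ by more than $\varepsilon$ have total measure less than $\varepsilon$.*

(c) *Given $\theta\in(0,1)$, $K$ and $\delta$, every sufficiently invariant $F$ splits into $(K,\delta)$-invariant sets $C,D$ with $\big||C|/|F|-\theta\big|<\delta$.*

*Proof.* (a) Use (F1) with $\beta$ much smaller than $\delta/|K|$, with $H_2(\beta)<\kappa(1-\beta)$, and with the $E_i$ very invariant, hence very large. The shapes are then $(K,\delta)$-invariant. The sum is at most $\sum_{i\le k}|E_i|^2e^{(H_2(\beta)-\kappa(1-\beta))|E_i|}$, which is small.

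(b) By the mean ergodic theorem, choose a finite $E$ such that $f_E(y)=|E|^{-1}\sum_{k\in E}f(ky)$ is very close to $\int f\,d\nu$ in $L^1$. On a tile of $(E,\delta)$-invariant shape, the averages of $f$ and $f_E$ differ by at most $2\delta\|f\|_\infty$. Apply Markov's inequality to the tile averages of $|f_E-\int f\,d\nu|$.

(c) Take a castle with very invariant shapes and small remainder. Let $Y_1$ be the union of the tiles over a fraction $\theta$ of each base. Then $\nu(Y_1)$ is close to $\theta$, and the set $\partial=\{y:Ky\text{ meets both }Y_1\text{ and }Y\setminus Y_1\}$ has very small measure.

For sufficiently invariant $F$, the mean ergodic theorem gives $y$ such that $Fy$ visits $Y_1$ and $\partial$ with nearly the right frequencies. Put $C=\{g\in F:gy\in Y_1\}$ and $D=F\setminus C$. If $Kg\subset F$ and $gy\notin\partial$, then $Kg$ lies in the same part as $g$. ∎

Fix finite partitions $P,R$, a finite set $E\subset G$ containing the identity, and $\tau>0$. A pair of patterns $(p,r)$ on $F$ is *typical* if the empirical distribution of $(p(kg),r(kg))_{k\in E}$, over those $g$ with $Eg\subset F$, is within $\tau$ of the law of $(P_E,R_E)$ in total variation.

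By Lemma 1(b), in castles with sufficiently invariant shapes, the tiles with atypical $(P_F(b),R_F(b))$ have arbitrarily small total measure.

**Lemma 2.** *Given $\eta>0$, one can choose $E,\tau$ so that for all sufficiently invariant $F$ and every pattern $r$ on $F$, at most $e^{(h(P\mid R)+\eta)|F|}$ patterns $p$ make $(p,r)$ typical.*

*Proof.* Choose $E$ with $H(P_E\mid R_E)<(h(P\mid R)+\eta/2)|E|$. Choose $\tau$ so that every distribution within $\tau$ of this law satisfies the same bound.

Let $p$ be uniformly distributed on the patterns being counted. Let $I=\{g:Eg\subset F\}$, and let $\mathbf g$ be uniform on $I$ and independent of $p$. Index patterns on $Eg$ by $E$. The law of $(p|_{E\mathbf g},r|_{E\mathbf g})$ is within $\tau$ of that of $(P_E,R_E)$. Since $r|_{E\mathbf g}$ is a function of $\mathbf g$,
$$\frac1{|I|}\sum_{g\in I}H(p|_{Eg})=H(p|_{E\mathbf g}\mid\mathbf g)\le H(p|_{E\mathbf g}\mid r|_{E\mathbf g})<(h(P\mid R)+\eta/2)|E| .$$
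The sets $Eg$ with $g\in I$, together with $|E|(|F|-|I|)$ suitable singletons, cover each point of $F$ exactly $|E|$ times. Shearer's inequality gives
$$H(p)\le(h(P\mid R)+\eta/2)|I|+(|F|-|I|)\log|P| .$$
This suffices when $|I|/|F|$ is close to $1$. ∎

## 3. Almost equivariant maps

In §§3–5 the action on $X$ has mean tracing.

The measurable maps $Y\to X$, modulo null sets, form a complete metric space under $d(\xi,\psi)=\int\rho(\xi,\psi)\,d\nu$. Note that $W(\xi_*\nu,\psi_*\nu)\le d(\xi,\psi)$. Let $\mathcal E$ be the closed subspace of equivariant maps. Put
$$\operatorname{def}_K(\xi)=\nu\{y:\xi(ky)\ne k\xi(y)\text{ for some }k\in K\}.$$
Suppose $\xi$ has the form $\xi(gb)=g\,x(b)$ on each tile of a castle with $(K,\delta)$-invariant shapes and remainder of measure less than $\delta$. Then $\operatorname{def}_K(\xi)<2\delta$.

The next lemma is the only place where mean tracing is used. It is akin to Austin's notion of $\bar d$-stability for subshifts.

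**Lemma 3.** *For every $\varepsilon>0$ there are $K,\delta$ such that every $\xi$ with $\operatorname{def}_K(\xi)<\delta$ is within $\varepsilon$ of $\mathcal E$.*

*Proof.* We first prove a one-step statement. Take $(K,\delta_0)$ from mean tracing for $\varepsilon$, and put $\delta=\varepsilon\delta_0$.

> If $\operatorname{def}_K(\xi)<\delta$, then for any $K',\delta'$ there is $\xi'$ with $d(\xi,\xi')<4\varepsilon$ and $\operatorname{def}_{K'}(\xi')<\delta'$.

Take a castle with very invariant shapes and very small remainder. For each tile $Fb$, divide $F$ into classes according to the value of $g^{-1}\xi(gb)$. On each class, $\xi$ follows a single orbit. If $Kg\subset F$ and $gb$ is not in the defect set, then $Kg$ lies in the class of $g$. So the points $gb$ for which $Kg$ leaves the class of $g$ have measure less than $2\delta$. Hence the classes that are not $(K,\delta_0)$-invariant occupy measure less than $2\delta/\delta_0=2\varepsilon$.

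Apply mean tracing to the other classes of the tile to get a point $x(b)$. Choosing the first suitable point of a countable dense set makes $x(b)$ measurable. Put $\xi'(gb)=g\,x(b)$ on tiles, and let $\xi'$ be constant on the remainder. This proves the one-step statement.

Now iterate it with summable accuracies, with sets $K'$ increasing to $G$, and with $\delta'\to0$. The maps form a Cauchy sequence. Its limit is equivariant because $G$ acts continuously. ∎

For a finite partition $P$ of $Y$ and $\varphi\in\mathcal E$, define
$$\operatorname{err}(P\mid\varphi)=\inf_Q\nu(Q\circ\varphi\ne P),\qquad h(P\mid\varphi)=\inf_Qh(P\mid Q\circ\varphi),$$
where $Q$ ranges over finite-valued Borel maps on $X$. By Fano's inequality, $h(P\mid\varphi)\to0$ as $\operatorname{err}(P\mid\varphi)\to0$ with $P$ fixed. Also $h(\varphi_*\nu)\ge h(P)-h(P\mid\varphi)$.

Call $\varphi$ an *embedding* if it is an isomorphism from $(Y,\nu)$ to $(X,\varphi_*\nu)$. Equivalently, $\operatorname{err}(P\mid\varphi)=0$ for all $P$ in a fixed countable generating family.

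Suppose a finite-valued map $Q$ is continuous on a compact set $Z\subset X$. Its level sets in $Z$ are a positive distance apart. So there are $r>0$ and a Borel map $Q'$ such that $Q'(x)=Q(z)$ whenever $z\in Z$ and $\rho(x,z)<r$. For all measurable $\xi,\psi$, Markov's inequality gives
$$\nu(Q'\circ\psi\ne Q\circ\xi)\le\nu(\xi\notin Z)+d(\xi,\psi)/r.\tag{1}$$
By (1) and Lusin's theorem, $\operatorname{err}(P\mid\cdot)$ is upper semicontinuous on $\mathcal E$. Thus the embeddings form a $G_\delta$ subset of $\mathcal E$.

**Lemma 4.**

(a) *Every invariant measure $m$ on $X$ is a limit of measures $\varphi_*\nu$ with $\varphi\in\mathcal E$. In particular $\mathcal E\ne\emptyset$, and the ergodic measures are dense.*

(b) *If $\nu(B)>0$ and the open set $U$ meets $\Omega$, then $\mathcal U(B,U)=\{\varphi\in\mathcal E:\nu(B\cap\varphi^{-1}U)>0\}$ is open and dense in $\mathcal E$.*

*Proof.* (a) Take a castle with very invariant shapes and small remainder. Since $\nu$ is nonatomic, we can choose $x(b)$ with distribution $m$ on each base. Put $\xi(gb)=g\,x(b)$ and apply Lemma 3.

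(b) Take a $1$-Lipschitz $f\ge0$ with $\{f>0\}=U$, and an invariant $m$ with $\int f\,dm>0$. Membership in $\mathcal U(B,U)$ means $\int_Bf\circ\varphi\,d\nu>0$, which is an open condition.

Let $\varphi\in\mathcal E$ and $t\in(0,1)$. Take a castle as in (a), and split each base according to the set $\{g\in F:gb\in B\}$. On a fraction $t$ of each piece, choose $x(b)$ with distribution $m$ and put $\xi(gb)=g\,x(b)$. Elsewhere put $\xi=\varphi$. Then $d(\varphi,\xi)\le t$ and
$$\int_Bf\circ\xi\,d\nu\ge\tfrac t2\,\nu(B)\int f\,dm .$$
This bound does not depend on the castle, and the defect of $\xi$ can be made arbitrarily small. Lemma 3 gives an element of $\mathcal U(B,U)$ within $2t$ of $\varphi$. ∎

## 4. Robust coding

We overwrite a fraction $\theta$ of an equivariant map with codewords drawn from a measure $\mu$. Condition (2) below says that the codewords can store what was overwritten, together with what the rest of the map fails to record.

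**Proposition 5.** *Let $\varphi\in\mathcal E$, let $P$ be a finite partition of $Y$, let $\mu$ be a free ergodic measure on $X$, and let $\theta\in(0,1)$ satisfy*
$$\theta h(\mu)>\theta h(P)+(1-\theta)h(P\mid\varphi).\tag{2}$$
*There is a nondecreasing function $\omega$, with $\omega(t)\to0$ as $t\to0$, such that for all $K$ and $\varepsilon>0$ some measurable $\xi\colon Y\to X$ satisfies:*

(i) *$\operatorname{def}_K(\xi)<\varepsilon$ and $d(\varphi,\xi)<\theta+\varepsilon$;*

(ii) *$W\big(\xi_*\nu,(1-\theta)\varphi_*\nu+\theta\mu\big)<\varepsilon$;*

(iii) *$\operatorname{err}(P\mid\psi)\le\varepsilon+\omega(d(\xi,\psi))$ for every $\psi\in\mathcal E$.*

The essential point is that $\omega$ does not depend on $K$ or $\varepsilon$.

*Proof.* **Step 1: constants.** By (2) and (F2), we can choose finite Borel partitions $A$ and $Q$ of $X$ such that:

* under $\mu$, the variables $A(gx)$, $g\in G$, are i.i.d., with a law $\alpha$ of entropy $a>0$;
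* $A$ is one of the coordinates of $Q$;
* with $R=Q\circ\varphi$, we have $\Gamma:=\theta a-\theta h(P)-(1-\theta)h(P\mid R)>0$.

Put $\eta=\Gamma/10$. Use Lemma 2 with this $\eta$ to define typical pairs $(p,r)$. Use it again, with a trivial partition in place of $R$, to define typical single patterns $p$.

Let $\alpha_*<1$ be the largest mass of $\alpha$, and put $V(u)=H_2(u)+u\log|Q|$. For $u\le1/2$, at most $e^{V(u)n}$ patterns of $Q$-symbols on at most $n$ sites differ from a given one in at most $un$ places. Fix $s\in(0,1/4)$ and $\kappa\in(0,\Gamma/2)$ with
$$V(2s)\le\eta,\qquad V(2s)+(\theta/4-s)\log\alpha_*\le-\kappa.\tag{3}$$

By Lusin's theorem, choose compact sets $Z_n$, $n\ge1$, on which $Q$ is continuous, with $(\varphi_*\nu+\mu)(X\setminus Z_n)\le4^{-n}/2$. Let $Q_n$ and $r_n$ be the map and radius in (1) for $Z_n$. Define
$$\omega(t)=\frac2s\inf_n\,(2^{-n}+t/r_n).$$

**Step 2: the random code.** Now fix $K$ and $\varepsilon$. Take a castle from Lemma 1(a), and split each shape as $F=C\sqcup D$ by Lemma 1(c). Call a quantity *negligible* if it can be made arbitrarily small by these choices. Thus the parts $C,D$ are as invariant as we wish. The measure of the remainder, the differences $|C|/|F|-\theta$, and $\sum_F|F|^2e^{-\kappa|F|}$ are negligible.

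A *message* is a pair $w=(F,p)$, where $F\in\mathcal S$ and $p$ is a pattern of $P$-symbols on $F$. For the finitely many messages, choose independent random points $x_w$ with law $\mu$. The *codeword* of $w$ is $c_w=(A(gx_w))_{g\in C}$. All the symbols $c_w(g)$, as $w$ and $g$ vary, are independent with law $\alpha$.

The message of a tile $Fb$ is $w=(F,P_F(b))$. On this tile put $\xi(gb)=gx_w$ for $g\in C$. At all other points put $\xi=\varphi$. Then (i) holds for every outcome, because $\xi$ follows a single orbit on each set $Cb$ and on each set $Db$. Write $q_0=Q\circ\xi$.

A *window* is a pair $(w,b)$, with $w=(F,p)$ a message and $b\in Y$ arbitrary. It *occupies* $Fb$. It is *true* if $b\in B_F$ and $p=P_F(b)$, and *false* otherwise. Let $q$ be a map from $Y$ to the alphabet of $Q$. The window *$u$-fits* $q$ if both of the following hold:

* **(W1)** The pattern $p|_C$ is typical. The pair $(p|_D,r)$ is typical for some $r$ that differs from $(q(gb))_{g\in D}$ in at most $u|F|$ places.
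* **(W2)** We have $\alpha^C(c_w)\le e^{-(a-\eta)|C|}$. The codeword $c_w$ differs from the $A$-coordinate of $(q(gb))_{g\in C}$ in at most $u|F|$ places.

A tile is *good* if its true window $0$-fits $q_0$. Apply Lemma 1(b) to the tiles $Cb$ and $Db$, and the weak law of large numbers to the codewords. This shows that the complement of the good tiles has negligible expected measure.

**Step 3: false windows rarely fit.** Fix $F\in\mathcal S$ and $b\in Y$. We claim that
$$\mathbb P\big(\text{some false window }((F,p),b)\ \ 2s\text{-fits }q_0\big)\le(1+|F|)e^{-\kappa|F|}.\tag{4}$$
Let $\mathcal N$ be the set of messages of the tiles that meet $Fb$. This set is not random, and $|\mathcal N|\le|F|$. The restriction of $q_0$ to $Fb$ depends only on $(x_v)_{v\in\mathcal N}$.

*Messages $w=(F,p)\notin\mathcal N$.* Condition on $(x_v)_{v\in\mathcal N}$. By Lemma 2, the number of $p$ satisfying (W1) is at most
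$$\exp\big(|C|(h(P)+\eta)+|D|(h(P\mid R)+\eta)+|F|V(2s)\big).$$
The codeword $c_w$ is independent of the conditioning, so (W2) has probability at most $\exp(|F|V(2s)-|C|(a-\eta))$. When $|C|/|F|$ is close enough to $\theta$, the product of these two bounds is at most $e^{(-\Gamma+5\eta)|F|}\le e^{-\kappa|F|}$.

*Messages $w=(F,p)\in\mathcal N$ with $(w,b)$ false.* Condition (W2) requires
$$c_w(g)=A(\xi(gb))\qquad(g\in J)\tag{5}$$
for some $J\subset C$ with $|C\setminus J|\le2s|F|$. There are at most $e^{V(2s)|F|}$ such sets $J$. Fix one.

The right side of (5) is either a nonrandom symbol or a variable $c_v(g')$, where $gb=g'b'$ and $(v,b')$ is a true window. It is never the variable $c_w(g)$ itself: that would give $b=b'$ and make $(w,b)$ true.

Draw an arrow from the left side of each equation to its right side. Each variable has at most one outgoing arrow, and there are no loops. So the directed cycles are disjoint and have length at least $2$. Deleting one arrow from each cycle leaves at least $|J|/2$ arrows and no directed cycle.

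Reveal the variables one at a time, each after the target of its remaining arrow. Each remaining equation then has conditional probability at most $\alpha_*$. So (5) has probability at most $\alpha_*^{|J|/2}$. Since $|C|\ge\theta|F|/2$, (3) bounds the probability of (W2) by $e^{-\kappa|F|}$. Summing over $w\in\mathcal N$ and adding the first case proves (4).

Call $y$ *ambiguous* if it is occupied by a false window that $2s$-fits $q_0$. For each shape $F$ there are at most $|F|$ points $b$ with $y\in Fb$. By (4) and Fubini's theorem, the ambiguous set has expected measure at most $2\sum_F|F|^2e^{-\kappa|F|}$, which is negligible.

**Step 4: fixing the code.** Let $Y_{\rm bad}$ consist of the ambiguous points and the points outside good tiles. We have shown that $\mathbb E\,\nu(Y_{\rm bad})$ is negligible.

The expectation of the distance in (ii) is also negligible. Indeed, it suffices to test finitely many continuous functions $f$. On the sets $Db$, apply Lemma 1(b) to $f\circ\varphi$. On the sets $Cb$, apply the mean ergodic theorem for $\mu$ to $f$.

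Finally, $\mathbb E\,\xi_*\nu\le\varphi_*\nu+\mu$. By Markov's inequality, with probability at least $1/2$,
$$\nu(\xi\notin Z_n)\le2^{-n}\quad\text{for all }n\ge1.\tag{6}$$
We may therefore fix an outcome satisfying (ii), (6) and $\nu(Y_{\rm bad})<\varepsilon/4$.

**Step 5: decoding.** Let $\psi\in\mathcal E$ and $n\ge1$, and put $q=Q_n\circ\psi$. By (1) and (6),
$$\beta:=\nu(q\ne q_0)\le2^{-n}+d(\xi,\psi)/r_n .$$
Call a window *noisy* if $q\ne q_0$ at more than a fraction $s$ of the points it occupies. The definitions give two facts:

* The true window of a good tile $s$-fits $q$, unless it is noisy.
* If a false window $s$-fits $q$ and is not noisy, then it $2s$-fits $q_0$. So it occupies only ambiguous points.

Take a $(\bigcup_{F\in\mathcal S}FF^{-1},\varepsilon/2)$-invariant set $\Lambda$. Given $y$, consider the windows $((F,p),gy)$ with $Fg\subset\Lambda$ that $s$-fit $q$. By a fixed rule, select a pairwise disjoint family of them that occupies as many points as possible. Guess the values of $P$ on each selected window from its pattern $p$, and guess a fixed symbol elsewhere. These guesses depend only on $(q(gy))_{g\in\Lambda}$.

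Let $M_1(y)$ count the points of $\Lambda y$ in $Y_{\rm bad}$, and let $M_2(y)$ count those where $q\ne q_0$. Any disjoint family of noisy windows inside $\Lambda y$ occupies at most $M_2/s$ points.

By the first fact, the good tiles inside $\Lambda y$ that are not noisy form one admissible family. It misses at most $\varepsilon|\Lambda|/2+M_1+M_2/s$ points. By maximality, the selected family misses no more.

By the second fact, the selected false windows occupy at most $M_1+M_2/s$ points. True windows give correct guesses. So at most $\varepsilon|\Lambda|/2+2M_1+2M_2/s$ guesses are wrong.

Integrate over $y$. For some $g\in\Lambda$, the guess for $P(gy)$ is wrong with probability at most $\varepsilon+2\beta/s$. Since $\psi$ is equivariant, this guess is a Borel function of $\psi(gy)$. Hence $\operatorname{err}(P\mid\psi)\le\varepsilon+2\beta/s$. Taking the infimum over $n$ gives (iii). ∎

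## 5. Proof of Theorem A

**Proposition 6.** *In the setting of Proposition 5, suppose $P$ is a generator. For every $\varepsilon>0$ there is an embedding $\psi$ with $d(\varphi,\psi)<\theta+\varepsilon$ and $W(\psi_*\nu,(1-\theta)\varphi_*\nu+\theta\mu)<\varepsilon$.*

*Proof.* By (2), $h(\mu)>h(P)$. So Fano's inequality gives, for each $\theta'\in(0,1)$, a number $\tau(\theta')>0$ such that
$$\operatorname{err}(P\mid\varphi')<\tau(\theta')\ \Longrightarrow\ (\varphi',\theta')\text{ satisfies (2)}.\tag{7}$$

Start with $(\varphi_0,\theta_0)=(\varphi,\theta)$. Suppose $(\varphi_n,\theta_n)$ satisfies (2), and let $\omega_n$ be its function from Proposition 5. Choose
$$0<\theta_{n+1}\le\min(\theta_n/2,\varepsilon/10)\quad\text{with}\quad\omega_n(5\theta_{n+1})<2^{-n}.$$
Next choose $t\in(0,\theta_{n+1})$ with $t+\omega_n(t)<\tau(\theta_{n+1})$.

Take $K,\delta$ from Lemma 3 for accuracy $t$. Apply Proposition 5 with $K$ and accuracy $\min(t,\delta)$ to obtain $\xi_n$. Lemma 3 gives $\varphi_{n+1}\in\mathcal E$ within $t$ of $\xi_n$. By (iii) and (7), the pair $(\varphi_{n+1},\theta_{n+1})$ satisfies (2), so the induction continues.

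We have $d(\varphi_n,\varphi_{n+1})\le\theta_n+2\theta_{n+1}\le2\theta_n$. Thus $\varphi_n$ converges to some $\psi\in\mathcal E$, and $d(\xi_n,\psi)\le5\theta_{n+1}$. By (iii),
$$\operatorname{err}(P\mid\psi)\le\theta_{n+1}+2^{-n}\quad\text{for all }n.$$
So $\psi$ is an embedding. Both estimates follow from (i) and (ii) for $\xi_0$, since $d(\xi_0,\psi)\le5\theta_1$. ∎

**Lemma 7.** *Suppose $G$ acts faithfully on $\Omega$. Every ergodic measure $\mu$ with $h(\mu)>c\ge0$ is a limit of free ergodic measures of entropy greater than $c$.*

*Proof.* In this proof, take for $(Y,\nu)$ the product of $(X,\mu)$ with a nontrivial Bernoulli shift. It is free and ergodic. Let $\varphi\in\mathcal E$ be the projection, and choose $P=Q\circ\varphi$ with $h(P)>c$. Since $\operatorname{err}(P\mid\varphi)=0$, upper semicontinuity gives $h(\psi_*\nu)\ge h(P)-h(P\mid\psi)>c$ for all $\psi\in\mathcal E$ near $\varphi$.

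Let $g\ne1$ have centralizer of finite index. Then $Y$ splits into finitely many components $B$ that are ergodic for this centralizer. By faithfulness, the open set $U_g=\{x:gx\ne x\}$ meets $\Omega$. By Lemma 4(b) and Baire's theorem, we can choose $\psi$ arbitrarily near $\varphi$ and in all the sets $\mathcal U(B,U_g)$, for all such $g$ and $B$. The set $\{y:g\psi(y)=\psi(y)\}$ is invariant under the centralizer and contains no component. Hence it is null.

Every other $g\ne1$ has infinitely many conjugates, and their fixed-point sets have equal $\psi_*\nu$-measure. If that measure were positive, a set of positive measure would have infinite stabilizers, contrary to (F3). So $\psi_*\nu$ is free. ∎

*Proof of Theorem A.* First suppose $h(\nu)<h_{\rm top}(X)$. Let $P$ be a finite generator, and let $\mu$ be any ergodic measure with $h(\mu)>h(\nu)$. One exists by the variational principle. By Lemma 7 we may assume that $\mu$ is free.

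For any $\varphi\in\mathcal E$, condition (2) holds when $\theta$ is close to $1$. Proposition 6 therefore gives embeddings $\psi$ with $\psi_*\nu$ arbitrarily close to $\mu$.

It remains to show that embeddings with support $\Omega$ are dense among all embeddings. The embeddings form a $G_\delta$ subset of $\mathcal E$, hence a Baire space, and $X$ has a countable base. So it suffices to show that embeddings in $\mathcal U(Y,U)$ are dense among them, for each open $U$ meeting $\Omega$.

Let $\varphi$ be an embedding and let $\theta$ be small. By Lemma 4(b) and upper semicontinuity, there is $\varphi'\in\mathcal U(Y,U)$ within $\theta$ of $\varphi$ with $\operatorname{err}(P\mid\varphi')<\tau(\theta)$. By (7), Proposition 6 applies to $(\varphi',\theta)$. The measure $(1-\theta)\varphi'_*\nu+\theta\mu$ gives positive mass to $U$. So, for small $\varepsilon$, we obtain an embedding in $\mathcal U(Y,U)$ within $3\theta$ of $\varphi$.

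Now suppose $h_{\rm top}(X)=\infty$. By Lemma 7, for any $\varphi$, $P$ and $\theta$ some free ergodic $\mu$ satisfies (2). By Proposition 5 and Lemma 3, each open set $\{\psi:\operatorname{err}(P\mid\psi)<1/k\}$ is dense in $\mathcal E$. Baire's theorem and Lemma 4(b) give an embedding with support $\Omega$. ∎

## 6. Proof of Corollary B

### Part 1

Let $\hat X=\{(x_n)_{n\in\mathbb Z}:Tx_n=x_{n+1}\}$, with the shift and the metric $\frac13\sum_i2^{-|i|}\rho(x_i,x'_i)$. Its invariant measures are the natural extensions of the $T$-invariant measures, and its topological entropy is $h_{\rm top}(T)$. Part 1 follows from Theorem A and the next lemma.

**Lemma 8.** *If $T$ has average shadowing, then $\hat X$ has mean tracing.*

*Proof.* Let $\varepsilon\in(0,1)$, take $\delta$ from average shadowing for $\varepsilon^2$, and put $\gamma=\min(\delta/4,\varepsilon)$. Let $F_j\subset\mathbb Z$ be disjoint $(\{0,1\},\gamma)$-invariant sets with union $U$, and let $x^j\in\hat X$. Put $z_n=x^j_n$ for $n\in F_j$. Since $U$ may be sparse, we pack many copies of it into a periodic pseudo-orbit.

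Take an integer $N>\max(\operatorname{diam}U+1,\,2/\delta,\,|U|/\varepsilon)$, and put $\ell=\lfloor\varepsilon N/|U|\rfloor\ge\varepsilon N/(2|U|)$. Choose $t_1,\dots,t_\ell$ successively so that, modulo $N$, the set $U+t_i$ meets the earlier translates in at most $\varepsilon|U|$ points. This is possible because the average overlap is at most $|U|\cdot\ell|U|/N\le\varepsilon|U|$. Let $U_i$ consist of those $n\in U$ for which $n+t_i$ is not covered earlier.

Define an $N$-periodic sequence by $y_{n+t_i}=z_n$ for $n\in U_i$. On the remaining residues $0\le n<N$, put $y_n=T^nx_0$ for a fixed $x_0\in X$. Then $Ty_n=y_{n+1}$ unless $n\equiv-1$, or some $F_j+t_i$ contains exactly one of $n,n+1$ modulo $N$. There are at most $1+2\gamma\ell|U|<\delta N$ exceptions per period. So $(y_n)$ is a $\delta$-average pseudo-orbit, and some $x$ traces it with average error less than $\varepsilon^2$.

The sets $U_i+t_i$ are disjoint modulo $N$. Hence, for some $i$ and infinitely many $m>0$,
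$$\sum_{n\in U_i}\rho(T^{n+t_i+mN}x,z_n)\le\varepsilon^2N/\ell\le2\varepsilon|U| .$$
Along a subsequence of these $m$, the limits $\hat x_n=\lim T^{n+t_i+mN}x$ exist for all $n\in\mathbb Z$. They define $\hat x\in\hat X$ with $\sum_{n\in U}\rho(\hat x_n,z_n)\le3\varepsilon|U|$. For each $k\in\mathbb Z$, invariance of the $F_j$ gives
$$\sum_j\sum_{n\in F_j}\rho(\hat x_{n+k},x^j_{n+k})\le(3\varepsilon+|k|\gamma)|U| .$$
Summing with weights $2^{-|k|}/3$, the total tracing error is less than $5\varepsilon|U|$. ∎

### Part 2

Haar measure has full support, so $\Omega=X$, and it suffices to prove mean tracing. We combine almost block independence, as in [RS], with the group law.

Take a bi-invariant metric $\rho$. For disjoint sets $F_1,\dots,F_k$ and $\mathbf x\in X^k$, put
$$N(\mathbf x)=\min_{x\in X}\sum_j\sum_{g\in F_j}\rho(gx,gx_j).$$
Since $G$ acts by automorphisms, $N(\mathbf u\mathbf v^{-1})\le N(\mathbf u)+N(\mathbf v)$. In particular $N(\mathbf x)\le N(\mathbf x\mathbf u)+N(\mathbf u)$. Averaging over $\mathbf u$ with respect to Haar measure on $X^k$ gives
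$$N(\mathbf x)\le2\int N\quad\text{for every }\mathbf x.\tag{8}$$

Let $\pi$ be a factor map from an i.i.d. field $\zeta$ onto Haar measure, with the shift $(g\zeta)(h)=\zeta(hg)$. Given $\varepsilon>0$, choose $\pi'$ depending only on a finite set $K$ of coordinates, with $\mathbb E\rho(\pi\zeta,\pi'\zeta)<\varepsilon$. Suppose the $F_j$ are $(K,\varepsilon)$-invariant.

Take independent copies $\zeta^0,\dots,\zeta^k$ of the field. Let $\zeta$ equal $\zeta^j$ on $F_j$ and $\zeta^0$ elsewhere; it is again such a field. If $Kg\subset F_j$, then $\pi'(g\zeta)=\pi'(g\zeta^j)$, so $\mathbb E\rho(g\pi\zeta,g\pi\zeta^j)<2\varepsilon$. The points $\pi\zeta^j$ are independent and Haar distributed. Hence $\int N\le3\varepsilon\sum|F_j|$, and (8) gives mean tracing. ∎

### Part 3

Rudolph and Schmidt [RS] proved that completely positive entropy implies that Haar measure is Bernoulli. So part 2 applies.

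Conversely, the Pinsker factor of Haar measure is a quotient $X/X_0$ by a closed invariant subgroup, and this quotient has zero topological entropy [LSW]. Full universality provides a fully supported measure on $X$ isomorphic to a Bernoulli shift. Its image in $X/X_0$ is a zero entropy factor of a Bernoulli shift, hence a point mass. That image has full support, so $X/X_0$ is trivial. ∎

### Part 4

Assume $h_{\rm top}(X)>0$. By (F3), the kernel $N$ of the action on $\Omega$ is finite. The group $G/N$ acts faithfully on $\Omega$, with the same invariant measures and with all entropies multiplied by $|N|$. It has free ergodic actions of every entropy: use Bernoulli shifts, and [DHZ] for entropy zero. The proof of Theorem A uses mean tracing only through Lemma 3. So it suffices to verify the one-step statement of that lemma for $G/N$ acting on $\Omega$.

Let $Y$ be a free ergodic $G/N$-action, and let $\xi\colon Y\to\Omega$ have small defect. Let $Y_0$ be a nontrivial Bernoulli shift over $G$. Lemma 3 for $G$ gives an equivariant map $\psi\colon Y\times Y_0\to X$ within $\varepsilon$ of $\xi$. It takes values in $\Omega$ almost everywhere.

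Take a castle in $Y$ with very invariant shapes and small remainder. For each tile $Fb$, measurably choose $x(b)\in\Omega$ minimizing $\sum_{g\in F}\rho(gx,\xi(gb))$ up to $\varepsilon|F|$. Compare with $x=\psi(b,y_0)$ and average over $y_0$. This shows that $\xi'(gb)=g\,x(b)$ is within $3\varepsilon$ of $\xi$. Its defect is arbitrarily small, as required. ∎

## 7. Proof of Theorem C

Use the five-letter alphabet $\mathcal A=\{0,1\}^2\cup\{*\}$ and the metric $\rho(x,y)=2^{-\min\{|i|:x_i\ne y_i\}}$ on $\mathcal A^{\mathbb Z}$. Let $\sigma$ be the shift. Write $\bar d$ for upper density along $n\ge0$, and put $\bar d(x,y)=\bar d\{n:x_n\ne y_n\}$.

Let $(u_n)_{n\ge0}$ be a normal binary sequence, let $v_n=\lfloor\log_2(n+1)\rfloor\bmod2$, and put $a_n=(u_n,v_n)$. For a word $w$, let
$$e_n(w)=|\{0\le i<n:w_i\ne a_i\}| .$$
For $10\le m\le N$, call a word $w$ of length $N$ *$m$-bad* if
$$e_n(w)\le n/10\quad(m\le n\le N)\qquad\text{and}\qquad e_N(w)\le N/m .$$
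Let $X\subset\mathcal A^{\mathbb Z}$ consist of the sequences containing no $m$-bad word for any $m$. To *erase* a symbol is to replace it by $*$. Erasing never decreases $e_n$, so it never creates a bad word.

**Mixing and periodic points.** Let $w,w'$ be words of $X$, and let $n\ge\max(|w|,|w'|)$. Consider the periodic sequence with period $w*^nw'*^n$. A subword meeting at most one copy of $w$ or $w'$ is obtained by erasure from a word of $X$, so it is not bad. In any other subword at least a third of the symbols are $*$, so it is not bad either. Thus this sequence lies in $X$. It follows that $X$ is mixing and has dense periodic points.

**Asymptotic average shadowing fails.** For $m\ge4$, the sequence $v$ takes each value more than $m/8$ times on $[0,m)$. So a bad word must contain both values of the second coordinate.

Let $z^k$ agree with $a$ on $\Delta_k=[2^k-1,2^{k+1}-1)$ and equal $*$ elsewhere. Since $v$ is constant on $\Delta_k$, we have $z^k\in X$. Put $x^{(n)}=\sigma^nz^k$ for $n\in\Delta_k$. This sequence has $O(\log N)$ jumps up to time $N$, so its average error tends to $0$.

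Suppose $x\in X$ traces it with average error $0$. Then $e_n(x)/n\to0$. Choose $m\ge10$ with $e_n(x)\le n/10$ for all $n\ge m$, and then $N\ge m$ with $e_N(x)\le N/m$. The word $x_{[0,N)}$ is $m$-bad, a contradiction.

**A repair estimate.** For $y\in\mathcal A^{\mathbb Z}$, let $I_L(y)$ be the set of positions at which a bad word of length at most $L$ begins. We claim that for each $\varepsilon>0$ there is $L$ such that every $y$ admits $x\in X$ with
$$\bar d(x,y)\le\varepsilon+L\,\bar d(I_L(y)).\tag{9}$$

Choose integers $q>2/\varepsilon$ and $J>4q/\varepsilon$. By normality, there is $L\ge2q$ such that
$$|\{0\le i<L-j:u_i\ne u_{i+j}\}|>L/5\qquad(1\le j\le J).$$
Let $I'=\{t:e_L(y_{[t,t+L)})\le L/10\}$. If $t$ and $t+j$ both lie in $I'$, then $a_i=a_{i+j}$ for all but at most $L/5$ indices $i<L-j$. So distinct elements of $I'$ are more than $J$ apart.

Obtain $x$ from $y$ by erasing the positions in $q\mathbb Z$ and the intervals $[t,t+2q)$ for $t\in I'\cup I_L(y)$. The erased set has upper density at most $1/q+2q/J+2q\,\bar d(I_L(y))$, which gives the bound in (9).

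Suppose $x$ contains an $m$-bad word of length $N$ starting at $t$.

* If $m\ge2q$, then $e_N\ge\lfloor N/q\rfloor>N/m$ for this word, a contradiction.
* If $m<2q$, note that the corresponding word of $y$ is also $m$-bad. Then $t\in I_L(y)$ if $N\le L$, and $t\in I'$ if $N>L$. In both cases its first $m$ symbols were erased, so $e_m=m$, a contradiction.

Hence $x\in X$.

**Average shadowing holds.** Fix $\varepsilon$, take $L$ as in (9), and take $\ell\ge L$ with $2^{-\ell}<\varepsilon$. Let $(x^{(n)})$ be a $\delta$-average pseudo-orbit in $X$. Put $y_n=x^{(n)}_0$ for $n\ge0$, and $y_n=*$ for $n<0$.

If $\rho(\sigma x^{(i)},x^{(i+1)})<2^{-\ell}$ for $n-\ell\le i<n+\ell$, then $y_{[n-\ell,n+\ell]}=x^{(n)}_{[-\ell,\ell]}$. So this equality fails on a set of upper density at most $\gamma=\ell2^{\ell+1}\delta$. It follows that $\bar d(I_L(y))\le\gamma$, and that the orbit of $y$ traces $(x^{(n)})$ with average error at most $\varepsilon+\gamma$.

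For small $\delta$, (9) gives $x\in X$ with $\bar d(x,y)\le2\varepsilon$. Since $\rho(\sigma^nx,\sigma^ny)\le\sum_i2^{-|i|}\mathbf 1[x_{n+i}\ne y_{n+i}]$, the two orbits have average distance at most $6\varepsilon$. So for small $\delta$, the point $x$ traces $(x^{(n)})$ with average error less than $8\varepsilon$. ∎

**Remark.** By [CT, Theorem 4.4], this subshift is not Besicovitch complete. Average shadowing implies the partial shadowing property of [CK]: a long finite pseudo-orbit can be repeated periodically, and a short one is traced by its first point. So $X$ is the example asked for at the end of [CK].

## 8. Proof of Theorem D

The last assertion of the theorem follows from Lemmas 8 and 4(a). Now assume only that the ergodic measures are dense. Write $\mathfrak m_n(x)=\frac1n\sum_{i<n}\delta_{T^ix}$.

Let $V$ be a nonempty closed connected set of invariant measures. Choose $\mu_k\in V$ and a nonincreasing sequence $r_k\to0$, with $r_0\ge1$, such that $W(\mu_k,\mu_{k+1})<r_k$ and every tail of $(\mu_k)_{k\ge1}$ is dense in $V$.

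We construct decreasing open sets $U_k$, increasing integers $N_k$, and ergodic measures $\lambda_k$ with $W(\lambda_k,\mu_k)<r_k$, such that
$$C_k=\{x\in U_k:W(\mathfrak m_n(x),\mu_k)<4r_{k-1}\text{ for all }n\ge N_k\}$$
has positive $\lambda_k$-measure. Begin with $U_1=X$, $N_1=1$ and any ergodic $\lambda_1$ within $r_1$ of $\mu_1$.

Suppose stage $k$ is complete. Choose an ergodic $\lambda$ with $W(\lambda,\mu_{k+1})<r_{k+1}$. Choose $s>0$ so small that $m=s\lambda_k+(1-s)\lambda$ also satisfies $W(m,\mu_{k+1})<r_{k+1}$. Put $c=s\lambda_k(C_k)>0$.

Both $\lambda_k$ and $\lambda$ are at distance less than $2r_k$ from $\mu_{k+1}$. By the ergodic theorem, for some $N$ the open set
$$O=\{x:W(\mathfrak m_N(x),\mu_{k+1})<2r_k\}$$
has $m(O)>1-cr_k/2$. Take $N_{k+1}>\max(N_k,N/r_k)$, and put
$$U_{k+1}=\{x\in U_k:W(\mathfrak m_n(x),\mu_k)<4r_{k-1}\text{ for }N_k\le n<N_{k+1}\}.$$
This set is open and contains $C_k$, so $m(U_{k+1})\ge c$. By density, there is an ergodic $\lambda_{k+1}$ so close to $m$ that
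$$W(\lambda_{k+1},\mu_{k+1})<r_{k+1},\qquad\lambda_{k+1}(U_{k+1})>c/2,\qquad\lambda_{k+1}(O)>1-cr_k/2 .$$

Apply the maximal ergodic inequality to the complement of $O$. Outside a set of $\lambda_{k+1}$-measure at most $c/2$, for every $n$, at most $r_kn$ of the points $x,\dots,T^{n-1}x$ lie outside $O$. For such $x$ and all $n\ge N_{k+1}$, convexity of $W$ gives
$$W(\mathfrak m_n(x),\mu_{k+1})\le\frac Nn+\frac1n\sum_{j<n}W(\mathfrak m_N(T^jx),\mu_{k+1})<4r_k .$$
Hence $\lambda_{k+1}(C_{k+1})>0$, which completes the induction.

By compactness there is $x\in\bigcap_k\overline{U_k}$. It satisfies $W(\mathfrak m_n(x),\mu_k)\le4r_{k-1}$ whenever $N_k\le n<N_{k+1}$. So $(\mathfrak m_n(x))$ and $(\mu_k)$ have the same set of limit points, namely $V$. ∎

## References

* [BJK] D. Buldağ, B. Jacelon, D. Kwietniak, *Even the vague specification property implies density of ergodic measures*, arXiv:2501.17820.
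* [Bu] D. Burguet, *Topological and almost Borel universality for systems with the weak specification property*, Ergodic Theory Dynam. Systems 40 (2020).
* [CK] M. E. Can, M. Kulczycki, *The interplay between partial specification, average shadowing, and Besicovitch completeness*, arXiv:2604.13189.
* [CM] N. Chandgotia, T. Meyerovitch, *Borel subsystems and ergodic universality for compact $\mathbb Z^d$-systems via specification and beyond*, arXiv:1903.05716.
* [CT] M. E. Can, A. Trilles, *On the weakness of the vague specification property*, arXiv:2411.01556.
* [DHZ] T. Downarowicz, D. Huczek, G. Zhang, *Tilings of amenable groups*, J. Reine Angew. Math. 747 (2019).
* [DP] A. Danilenko, K. K. Park, *Generators and Bernoullian factors for amenable actions and cocycles on their orbits*, Ergodic Theory Dynam. Systems 22 (2002).
* [DTY] Y. Dong, X. Tian, X. Yuan, *Ergodic properties of systems with asymptotic average shadowing property*, J. Math. Anal. Appl. 432 (2015).
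* [DWWZ] T. Downarowicz, B. Weiss, M. Więcek, G. Zhang, *Universality of $G$-subshifts with specification*, arXiv:2504.13307.
* [KKO] M. Kulczycki, D. Kwietniak, P. Oprocha, *On almost specification and average shadowing properties*, Fund. Math. 224 (2014).
* [KL] D. Kerr, H. Li, *Ergodic Theory: Independence and Dichotomies*, Springer, 2016.
* [KŁO] D. Kwietniak, M. Łącka, P. Oprocha, *Generic points for dynamical systems with average shadowing*, arXiv:1603.04091.
* [Kr] W. Krieger, *On entropy and generators of measure-preserving transformations*, Trans. Amer. Math. Soc. 149 (1970).
* [LCZ] Liu, Chen, Zhou, *Katok's intermediate entropy conjecture for amenable group actions*, arXiv:2608.10889.
* [LS] D. Lind, K. Schmidt, *Homoclinic points of algebraic $\mathbb Z^d$-actions*, J. Amer. Math. Soc. 12 (1999).
* [LSW] D. Lind, K. Schmidt, T. Ward, *Mahler measure and entropy for commuting automorphisms of compact groups*, Invent. Math. 101 (1990).
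* [LT] D. Lind, J.-P. Thouvenot, *Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations*, Math. Systems Theory 11 (1977/78).
* [Me] T. Meyerovitch, *Positive sofic entropy implies finite stabilizer*, Entropy 18 (2016).
* [OW] D. Ornstein, B. Weiss, *Entropy and isomorphism theorems for actions of amenable groups*, J. Analyse Math. 48 (1987).
* [QS] A. Quas, T. Soo, *Ergodic universality of some topological dynamical systems*, Trans. Amer. Math. Soc. 368 (2016).
* [RS] D. Rudolph, K. Schmidt, *Almost block independence and Bernoullicity of $\mathbb Z^d$-actions by automorphisms of compact abelian groups*, Invent. Math. 120 (1995).
* [ZR] W. Zhang, X. Ren, *Ergodic measures of intermediate entropies for amenable group actions with an approximate product property*, arXiv:2610.09949.
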